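\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{t}}
\newcommand{\Bt}{\widetilde{B}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Period Maps and the Second Homotopy Group}
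\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the period map of a projective family of complex surfaces
is zero on the second homotopy group of the base. The geometric genus is
arbitrary, and the fibers may acquire rational double points as long as
the variation of Hodge structure extends across them. For smooth
polarized families of any dimension, we prove that the alternating sum
of the Griffiths classes vanishes on spheres. Both statements come from
a trace identity in the quantum cohomology of a Hamiltonian fibration.

As a corollary, the conjecture of Carlson and Toledo on the second
cohomology of K\"ahler groups holds for every compact K\"ahler manifold
that carries such a family of surfaces with infinite monodromy. The same
is true for many families of higher dimension, including smooth families
of complete intersections.
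\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Period maps and K\"ahler groups}

\subsubsection{}

Our subject is a topological constraint on the periods of algebraic
varieties. Let $B$ be a connected complex manifold with universal cover
$\Bt$ and let $\cV$ be a polarized real variation of Hodge structure on
$B$. Its period map $\Phi:\Bt\to D$, with values in a connected period
domain, induces
\begin{equation}\label{Phi*}
\Phi_*:\pi_2(B)=\pi_2(\Bt)\to\pi_2(D)\,.
\end{equation}
One says that $\Phi$ \emph{kills} $\pi_2$ if \eqref{Phi*} is zero.

This is automatic when $D$ is a bounded symmetric domain, as it is for
curves, abelian varieties, and K3 surfaces. Most period domains,
however, contain essential spheres. For surfaces of geometric genus
$a\ge 2$, the domain $D$ is homotopy equivalent to $SO(2a)/U(a)$ and
$\pi_2(D)=\Z$.

\subsubsection{}

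The interest in \eqref{Phi*} comes from the following conjecture, see
\cite{Kollar,KKM}.

\begin{Conjecture}[Carlson--Toledo]\label{con}
If the fundamental group $\Gamma$ of a compact K\"ahler manifold is
infinite, then $H^2(\Gamma,\R)\ne0$, possibly after passing to a
subgroup of finite index.
\end{Conjecture}

Reznikov proved this for groups without Kazhdan's property (T)
\cite{Rez}. It is also known when $\Gamma$ has a linear representation
with nonzero first cohomology, see \cite{KKM}. For linear groups, this
focuses the problem on rigid representations, which come from complex
variations of Hodge structure by a theorem of Simpson \cite{Simpson}.

Klingler, Koziarz, and Maubon \cite{KKM} treated that case under
additional assumptions on the variation, and related the general case
to the following

\begin{Question}\label{que}
Does the period map kill $\pi_2$?
\end{Question}

\subsubsection{}\label{s_Griffiths}

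The link between the two is the \emph{Griffiths class}
\[
\gamma(\cV)=\sum_{p,q} p\,c_1(\cV^{p,q})\in H^2(B,\R)\,.
\]
By \cite[Section 7]{Griffiths}, it is represented by a closed
semipositive $(1,1)$-form whose kernel at each point is the kernel of
$d\Phi$. On a compact K\"ahler manifold it is therefore nonzero unless
$\Phi$ is constant. By the Hopf exact sequence
\begin{equation}\label{Hopf}
0\to H^2(\pi_1(B),\R)\to H^2(B,\R)\to \operatorname{Hom}(\pi_2(B),\R)\,,
\end{equation}
it comes from the fundamental group precisely when it vanishes on
spheres.

\subsection{Families of surfaces}

\subsubsection{}

Let $f:\cX\to B$ be a flat projective morphism whose fibers are
connected surfaces with at worst rational double points. We fix a
relatively ample line bundle $L$ and assume that the locus
$\Delta\subset B$ of singular fibers is not all of $B$.

\begin{Definition}\label{d_unr}
We call $f$ an \emph{unramified family of surfaces} if the local system
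$R^2f_*\Q$ on $B\setminus\Delta$ extends to a local system on $B$.
\end{Definition}

In this case the primitive cohomology groups $\cP^1$ and $\cP^2$ of the
smooth fibers extend to polarized variations of Hodge structure on $B$,
see Section \ref{s_sim}. Our main result answers Question \ref{que} for
these variations.

\begin{Theorem}\label{t_surf}
For every unramified family of surfaces, the period map of $\cP^2$
kills $\pi_2$.
\end{Theorem}

\noindent
No compactness is required of $B$, and there is no restriction on the
Hodge numbers or the Kodaira dimension of the fibers.

\subsubsection{}

Allowing double points matters for compact bases. Complete families of
smooth surfaces are special, while complete families with rational
double points are easy to find. A general net of sufficiently ample
surfaces in any smooth projective threefold is an example.

Any projective family with smooth general fiber and at worst rational
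double points, over a projective base, becomes unramified after a
generically finite base change. Indeed, its local monodromy groups are
finite, so it suffices to take a smooth projective model of the cover on
which the monodromy is trivial modulo $3$.

\subsection{Higher dimensions}

\subsubsection{}

By a \emph{smooth polarized family} we mean a proper holomorphic
submersion $f:\cX\to B$ with connected fibers of dimension $n\ge1$,
together with a closed real $2$-form on $\cX$ that restricts to a
K\"ahler form on every fiber. Such a form exists if $f$ is projective or
$\cX$ is K\"ahler. We denote by $\cP^k$, $0\le k\le n$, the primitive
part of $R^kf_*\R$.

\begin{Theorem}\label{t_Griff}
For every smooth polarized family, the class
\begin{equation}\label{alt}
\sum_{k=0}^n(-1)^k\,(n-k+1)\,\gamma(\cP^k)\in H^2(B,\R)
\end{equation}
vanishes on $\pi_2(B)$.
\end{Theorem}

\noindent
The polarization cannot be dropped, see Section \ref{s_twistor}.

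\subsubsection{}

The \emph{level} of a variation is the largest $|p-q|$ with
$\cV^{p,q}\ne0$. We call a variation \emph{classical} if its period map
is constant or its period domain is a bounded symmetric domain. This
includes all variations of level at most $1$, and those of level $2$
whose extreme Hodge numbers equal $1$. The period map of a classical
variation kills $\pi_2$, so its Griffiths class vanishes on spheres.

\begin{Corollary}\label{c_level}
Suppose that in a smooth polarized family at most one of the $\cP^k$ is
not classical, and that it has level at most $3$. Then the period maps
of all $\cP^k$ kill $\pi_2$.
\end{Corollary}

\noindent
For instance, this applies to threefolds with $h^{2,0}\le1$ and to
threefolds with $h^{3,0}=0$.

\subsection{Cohomology of the fundamental group}

\subsubsection{}

The results above give the following cases of Conjecture \ref{con}. No
passage to a subgroup is needed.

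\begin{Theorem}\label{t_CT}
Let $B$ be a compact K\"ahler manifold with fundamental group $\Gamma$.
Suppose $B$ carries either
\begin{enumerate}
\item[\textup{(a)}] an unramified family of surfaces, or
\item[\textup{(b)}] a smooth polarized family in which the degrees $k$
of the nonclassical $\cP^k$ all have the same parity.
\end{enumerate}
Let $d$ be the generic rank of the joint period map of all $\cP^k$. Then
there is a class $\xi\in H^2(\Gamma,\R)$ with $\xi^d\ne0$. If the
monodromy on the rational cohomology of the fibers is infinite, then
$d>0$ and so $H^2(\Gamma,\R)\ne0$.
\end{Theorem}

\subsubsection{}

Condition (b) holds for complete intersections of ample divisors in a
fixed smooth projective variety, for fibers without odd cohomology, for
the threefolds mentioned above, and for fourfolds with $h^{3,0}=0$. A
weaker conclusion, valid for all smooth polarized families, is given in
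Proposition \ref{p_general}.

\subsection{Sections and quantum multiplication}

\subsubsection{}

A sphere in $B$ is generally far from holomorphic. What survives on the
pullback of a smooth polarized family to $S^2$ is the structure of a
Hamiltonian fibration. We deduce Theorem \ref{t_Griff} from the index
theorem and the following

\begin{Theorem}\label{t_Ham}
Let $P\to S^2$ be a Hamiltonian fibration with closed fibers of real
dimension $2n$ and vertical tangent bundle $T$. Then
\[
\int_P c_1(T)\,c_n(T)=0\,.
\]
\end{Theorem}

\subsubsection{}

Counts of pseudoholomorphic sections of $P$ define an invertible
operator $\sS$ on the cohomology of the fiber, introduced by Seidel
\cite{Seidel}. Lalonde, McDuff, and Polterovich used it to show that
$H^*(P,\Q)$ splits additively \cite{LMP,McDuff}, and McDuff showed that
the ring splits under vanishing assumptions on Gromov--Witten invariants
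\cite{McDuff}. For certain four-dimensional fibers, the index
$\frac1{24}\int_Pc_1c_2$ is constrained modulo $2$ by Seiberg--Witten
theory \cite{BK}.

The number in Theorem \ref{t_Ham} is the classical term in a supertrace
of quantum multiplication by $c_1(T)$. We show that this supertrace is
the supertrace of
\[
\mu-\sS^{-1}\mu\,\sS\,,
\]
where $\mu$ is the grading operator. The identity responsible for this,
Proposition \ref{p_inter}, is a counterpart of the intertwining relation
between shift operators and the quantum connection
\cite[Section 8.2]{MO}. That relation concerns fibrations built from a
torus action and is proved by localization. No group acts in our
situation, and we use associativity instead.

\subsubsection{}

Theorem \ref{t_surf} needs a further step. Double points can be resolved
simultaneously over small open sets of $B$, but the polarization then
has degree zero on the exceptional curves, and the local resolutions
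involve a choice of Weyl chambers.

Over a sphere, the local system of cohomology groups is trivial. A
generic flat class, which need not be of type $(1,1)$, selects a chamber
at all singular fibers at once. Moving the polarization in the direction
of this class produces a Hamiltonian fibration. Locally, this is the
mechanism behind Kronheimer's families of symplectic forms
\cite{Kronheimer} and the fragility of squared Dehn twists
\cite{Seidel4}.

\subsection{Further directions}

\subsubsection{}

We do not settle Conjecture \ref{con}, nor Question \ref{que} for
abstract variations. The argument uses the whole fiber. It says nothing
about a general direct summand of its cohomology, or about a variation
that extends across fibers with worse singularities. Quotient
singularities with $\Q$-Gorenstein smoothings are the next case to
consider.

\subsubsection{}

For $n\ge3$ we control only the combination \eqref{alt}. We do not know
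whether each class $\gamma(\cP^k)$ vanishes on spheres. If it does, the
parity condition in Theorem \ref{t_CT} may be removed.

\section{Hamiltonian fibrations}

In this section we prove Theorem \ref{t_Ham}. Cohomology has rational
coefficients throughout the section.

\subsection{Conventions}

\subsubsection{}

A \emph{Hamiltonian fibration} is a smooth fiber bundle $\pi:P\to S^2$,
with closed connected fiber $M$ of dimension $2n>0$, together with a
closed $2$-form $\Omega$ on $P$ that is nondegenerate on the fibers.
These are the bundles obtained by clutching with a loop of Hamiltonian
diffeomorphisms, see \cite{LMP}.

Adding to $\Omega$ a large multiple of the area form of $S^2$, we may
assume that it is symplectic and that $\pi$ is holomorphic for some
compatible almost complex structure $J$. We write $i:M\to P$ for the
inclusion of a fiber and set
\[
F=i_*1\,,\qquad C=c_1(T)\,.
\]
Thus $c_1(P)=C+2F$, and cup product by $F$ equals $i_*i^*$.

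\subsubsection{}

We use the genus zero Gromov--Witten invariants
$\langle\,\cdots\rangle_\beta$ of the closed symplectic manifold $P$,
together with their dimension, divisor, and associativity properties
\cite{FO,LT}. They vanish unless $\beta\in H_2(P,\Z)$ is the class of a
$J$-holomorphic stable map. For such a class $F\cdot\beta\ge0$, and
$\Omega(\beta)>0$ if $\beta\ne0$.

Let $\Lambda$ be the field of series $\sum a_jq^{r_j}$ with $a_j\in\Q$
and real exponents $r_j\to+\infty$, and put
\[
H=H^*(P)\otimes\Lambda\,,\qquad H_M=H^*(M)\otimes\Lambda\,.
\]

\subsubsection{}

For $A\in H^2(P)$ and $m\ge0$, define an operator $\sM_m(A)$ on $H$ by
\[
\int_P\big(\sM_m(A)\,x\big)\cup y=
\sum_{F\cdot\beta=m}q^{\Omega(\beta)}\,\langle A,x,y\rangle_\beta\,.
\]
The sum lies in $\Lambda$ by Gromov compactness. These are the
components of quantum multiplication by $A$, sorted by the degree over
$S^2$. They preserve the parity of the cohomological degree, and
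\begin{equation}\label{classical}
\sM_0(A)=A\cup{}+\textup{terms with positive powers of $q$}\,.
\end{equation}

Quantum multiplications by $F$ and $C$ commute, and do so for each total
curve class separately. The parts of degree $0$ and $1$ over $S^2$ read
\begin{align}
[\sM_0(F),\sM_0(C)]&=0\,,\label{comm0}\\
[\sM_0(F),\sM_1(C)]+[\sM_1(F),\sM_0(C)]&=0\,.\label{comm1}
\end{align}

\subsection{Counting sections}

\subsubsection{}

For $F\cdot\beta=1$, define an operator $\sT_\beta$ on $H^*(P)$ by
\[
\int_P(\sT_\beta\,x)\cup y=\langle x,y\rangle_\beta\,.
\]
The right-hand side vanishes unless
$\deg x+\deg y=2n+4+2\,C\cdot\beta$. Hence
\begin{equation}\label{degt}
\deg\sT_\beta=-2-2\,C\cdot\beta\,.
\end{equation}
Put $\sT=\sum q^{\Omega(\beta)}\sT_\beta$. The divisor equation gives
\begin{equation}\label{divisor}
\sM_0(F)=i_*i^*\,,\qquad \sM_1(F)=\sT\,,\qquad
\sM_1(C)=\sum_{F\cdot\beta=1}(C\cdot\beta)\,q^{\Omega(\beta)}\,\sT_\beta\,.
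\end{equation}

\subsubsection{}

The \emph{Seidel operator} is
\[
\sS=i^*\,\sT\,i_*\in\operatorname{End}(H_M)\,.
\]
Its matrix coefficients count sections through given cycles in two
fibers. We need the following result, proved for arbitrary closed
symplectic fibers in \cite{McDuff}.

\begin{Theorem}[\cite{Seidel,LMP,McDuff}]\label{t_Seidel}
The operator $\sS$ is invertible.
\end{Theorem}

\noindent
The references work over a finer Novikov ring. Up to an overall power of
$q$, our operator is the image of theirs under a homomorphism of
coefficient rings.

\subsubsection{}

Let $\mu$ be the operator on $H_M$ that acts on $H^k(M)$ by $k/2$. By
\eqref{degt}, the operator $i^*\sT_\beta\,i_*$ has degree
$-2\,C\cdot\beta$. Together with \eqref{divisor}, this gives
\begin{equation}\label{homog}
i^*\,\sM_1(C)\,i_*=\sS\,\mu-\mu\,\sS\,.
\end{equation}

\subsection{A basis adapted to quantum multiplication}

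\subsubsection{}\label{s_free}

By Theorem \ref{t_Seidel}, the map $i^*$ is surjective and $i_*$ is
injective. The complement of a fiber is homotopy equivalent to $M$, so
we have an exact sequence
\[
0\to H_M\xrightarrow{\ i_*\ }H\xrightarrow{\ i^*\ }H_M\to0\,.
\]
Since $F\cup{}=i_*i^*$, it follows that $H$ is a free module over
\[
R=\Lambda[F]/(F^2)\,,
\]
and any lift of a basis of $H_M$ is an $R$-basis of $H$. The same holds
with $\Q$ in place of $\Lambda$.

Consider the map
\[
j=\sT\,i_*:H_M\to H\,.
\]
It preserves parity and $i^*j=\sS$ is invertible. Therefore $j$ extends
to an isomorphism of $\Z/2$-graded $R$-modules
\begin{equation}\label{jiso}
R\otimes_\Lambda H_M\xrightarrow{\ \sim\ }H\,.
\end{equation}

\subsubsection{}

By \eqref{comm0}, the operator $\sM_0(C)$ is $R$-linear. Let
$\overline{\sM}$ be the operator it induces on $H/FH=H_M$. If
$a=i^*x$, then $i_*a=Fx$, and so
\begin{equation}\label{sub}
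\sM_0(C)\,i_*=i_*\,\overline{\sM}\,.
\end{equation}

\begin{Proposition}\label{p_inter}
Under the isomorphism \eqref{jiso},
\[
\sM_0(C)=\overline{\sM}+F\,\big(\mu-\sS^{-1}\mu\,\sS\big)\,.
\]
\end{Proposition}

\begin{proof}
Compose \eqref{comm1} on the right with $i_*$. Using \eqref{divisor} and
$i^*i_*=0$, we get
\[
i_*i^*\,\sM_1(C)\,i_*+\sT\,\sM_0(C)\,i_*-\sM_0(C)\,\sT\,i_*=0\,.
\]
By \eqref{homog} and \eqref{sub}, this says
\[
\sM_0(C)\,j=j\,\overline{\sM}+i_*\,(\sS\,\mu-\mu\,\sS)\,.
\]
It remains to note that $Fj=i_*i^*j=i_*\sS$, so that
$i_*=Fj\,\sS^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{t_Ham}}

\subsubsection{}

An even $R$-linear endomorphism of $H$ has a supertrace $\Str\in R$,
which may be computed in any homogeneous basis.

\begin{Lemma}\label{l_trace}
For $A\in H^2(P)$, we have
\[
\Str(A\cup{})=\Big(\int_PA\,c_n(T)\Big)\,F\,.
\]
\end{Lemma}

\begin{proof}
Choose a homogeneous basis $\{e_a\}$ of $H^*(P)$ over
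$H^*(S^2)=\Q[F]/(F^2)$, as in Section \ref{s_free}. The pairing
$\pi_*(xy)$ is perfect, because modulo $F$ it is the Poincar\'e pairing
of $M$. Let $\{e^a\}$ be the dual basis, so that
$\pi_*(e_a\,e^b)=\delta_{ab}$.

By the Leray--Hirsch theorem,
\[
H^*(P\times_{S^2}P)=H^*(P)\otimes_{H^*(S^2)}H^*(P)\,.
\]
The fiberwise diagonal acts as the identity correspondence, so its class
is $\sum(-1)^{\deg e_a}e_a\otimes e^a$, just as for a single manifold.
Its normal bundle is $T$. Restricting the class to the diagonal gives
\[
c_n(T)=\sum_a(-1)^{\deg e_a}\,e_a\,e^a\,.
\]
Therefore $\pi_*(A\,c_n(T))=\sum(-1)^{\deg e_a}\pi_*(A\,e_a\,e^a)$,
which is the supertrace.
\end{proof}

\subsubsection{}

We now compute the coefficient of $F$ in $\Str\sM_0(C)$ in two ways.

In the basis $\{e_a\}$, formula \eqref{classical} and Lemma
\ref{l_trace} show that it equals
\[
\int_Pc_1(T)\,c_n(T)+\textup{terms with positive powers of $q$}\,.
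\]
By Proposition \ref{p_inter}, it is also the supertrace of
$\mu-\sS^{-1}\mu\,\sS$ on $H_M$. Since $\sS$ is even, this is zero.
Taking the coefficient of $q^0$ proves the theorem. \qed

\subsubsection{Example}

Let $P=S^3\times_{S^1}M$ for a Hamiltonian circle action with isolated
fixed points. By localization, $\int_Pc_1(T)\,c_n(T)$ is, up to sign,
the sum of all tangent weights at all fixed points. In this case the
theorem recovers the classical fact that this sum is zero, see
\cite{Hattori}.

\section{Hodge bundles over a sphere}

Here we translate Theorem \ref{t_Ham} into Hodge theory and prove the
results on smooth families.

\subsection{The index formula}

\subsubsection{}

Let $\pi:P\to S^2$ be a smooth fiber bundle whose fibers are compact
complex $n$-manifolds, with smoothly varying complex structure. Assume
each fiber admits a K\"ahler metric. The Hodge numbers are then
constant, and the Dolbeault groups of the fibers form smooth vector
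bundles $\cH^{p,q}$ on $S^2$. The following formula is well known, see
for example \cite{BCOV}.

\begin{Proposition}\label{p_index}
We have
\[
\sum_{p,q}(-1)^{p+q}\,p\,\deg\cH^{p,q}=-\frac1{12}\int_Pc_1(T)\,c_n(T)\,.
\]
\end{Proposition}

\begin{proof}
Let $x_1,\dots,x_n$ be the Chern roots of $T$. The index theorem for
families \cite{AS}, applied to the fiberwise $\bar\partial$-operators,
gives
\[
\sum_{p,q}(-1)^{p+q}\,y^p\,\ch\cH^{p,q}
=\pi_*\prod_a\frac{x_a\,(1-y\,e^{-x_a})}{1-e^{-x_a}}\,.
\]
The derivative of the product at $y=1$ is
\[
-\sum_a\frac{x_a}{e^{x_a}-1}\prod_{b\ne a}x_b
=-c_{n-1}+\frac n2\,c_n-\frac1{12}\,c_1c_n+\dots\,.
\]
Now take the term of degree $n+1$.
\end{proof}

\subsubsection{Example}\label{s_twistor}

For the twistor family of a K3 surface, $\cH^{2,0}$ has degree $-2$ and
$c_1(T)=2F$. Both sides of the formula equal $-4$. In this family every
fiber is K\"ahler, but no flat class is K\"ahler on all fibers. Thus the
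left-hand side need not vanish in the absence of a polarization.

\subsection{Proof of Theorem \ref{t_Griff}}

Let $u:S^2\to B$ be a smooth map and let $P=u^*\cX$. The polarization
pulls back to a closed form that makes $P$ a Hamiltonian fibration, and
the complex structure of the fibers is compatible with it. Theorem
\ref{t_Ham} and Proposition \ref{p_index} give
\begin{equation}\label{altk}
\sum_{l=0}^{2n}(-1)^l\int_{S^2}u^*\gamma(R^lf_*\R)=0\,.
\end{equation}

By the Lefschetz decomposition, a Tate twist of $\cP^k$ occurs once in
each of the $n-k+1$ degrees $k,k+2,\dots,2n-k$. A Tate twist changes the
Griffiths class by a multiple of the first Chern class of a flat bundle,
which is zero in real cohomology. Hence \eqref{altk} is the value of
\eqref{alt} on $u$. \qed

\subsection{Period domains of small level}

\subsubsection{}

\begin{Lemma}\label{l_level}
Let $\cV$ be a polarized real variation of Hodge structure of level at
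most $3$. If $\gamma(\cV)$ vanishes on $\pi_2(B)$, then the period map
of $\cV$ kills $\pi_2$.
\end{Lemma}

\begin{proof}
Fix a sphere in $\Bt$. All degrees below are taken on this sphere. We
use that $\pi_2$ of a Lie group vanishes, so that $\pi_2(G/V)$ embeds in
$\pi_1(V)$ for any homogeneous space.

Suppose the weight is $2m$. Let $A=\cV^{m+1,m-1}$ have rank $a$, and let
$b$ be the rank of $\cV^{m,m}$. The domain
\[
D=SO(2a,b)^\circ\big/\big(U(a)\times SO(b)\big)
\]
is homotopy equivalent to $SO(2a)/U(a)$. Hence an element of $\pi_2(D)$
is determined by $\deg A$. The bundle $\cV^{m,m}$ is real and
$\cV^{m-1,m+1}=\overline{A}$, so the value of $\gamma(\cV)$ is
$2\deg A$.

Suppose the weight is $2m+1$. Let $A=\cV^{m+2,m-1}$ and
$A'=\cV^{m+1,m}$ have ranks $a$ and $b$. Then
\[
D=Sp(2a+2b,\R)\big/\big(U(a)\times U(b)\big)\,,
\]
and an element of $\pi_2(D)$ is determined by $\deg A$ and $\deg A'$.
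The fibers of $A\oplus\overline{A'}$ are maximal definite subspaces for
the flat Hermitian form given by the polarization. Such subspaces form a
contractible space, so $\deg A=\deg A'$. The value of $\gamma(\cV)$ is
therefore $3\deg A+\deg A'=4\deg A$.
\end{proof}

\subsubsection{}

In the situation of Corollary \ref{c_level}, the classical terms of
\eqref{alt} vanish on spheres. By Theorem \ref{t_Griff}, so does the
remaining term. The corollary now follows from Lemma \ref{l_level}.

\section{Rational double points}

In this section $f:\cX\to B$ is an unramified family of surfaces. We
construct a Hamiltonian fibration over a general sphere in $B$ and prove
Theorem \ref{t_surf}.

\subsection{Simultaneous resolution}\label{s_sim}

\subsubsection{}

We recall the following facts from \cite{Brieskorn,Slodowy}. A rational
double point determines a simply laced root system, with Cartan space
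$\fh$ and Weyl group $W$.

The base of its semiuniversal deformation is the germ of $\fh/W$, and
the smooth fibers lie over $\fh_{\mathrm{reg}}/W$. The second homology
of a smooth fiber is the root lattice, with negative definite
intersection form. The monodromy on this lattice is the reflection
action of the deck group $W$ of
$\fh_{\mathrm{reg}}\to\fh_{\mathrm{reg}}/W$.

After pullback to $\fh$, the deformation has a simultaneous minimal
resolution. Parallel transport from $0\in\fh$ to a regular point takes
the exceptional curves to a system of simple roots. The $|W|$ points of
$\fh$ above a given point of $\fh_{\mathrm{reg}}/W$ give identifications
that differ by monodromy. Hence every system of simple roots arises in
this way.

\subsubsection{}

Let $b\in B$ and let $U$ be a small ball around $b$. By Definition
\ref{d_unr}, the rational second homology groups of the fibers $X_s$,
$s\in U\setminus\Delta$, are canonically identified with each other.

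\begin{Lemma}\label{l_chamber}
There is a finite set of nonzero classes $\Sigma_b\subset H_2(X_s,\Q)$
with the following property. If $\eta\in H^2(X_s,\R)$ is nonzero on
every element of $\Sigma_b$, then $f$ has a simultaneous resolution over
$U$ in which $\eta$ is positive on all exceptional curves of the fiber
over $b$.
\end{Lemma}

\begin{proof}
Near a singular point $x\in X_b$, the family is induced by a map
\[
\phi_x:U\to\fh_x/W_x\,,
\]
which takes $U\setminus\Delta$ to the regular locus. The root lattice of
$x$ embeds in $H_2(X_s,\Q)$, because its intersection form is
nondegenerate. Let $\Sigma_b$ be the union over all $x$ of the images of
the roots.

The monodromy of $U\setminus\Delta$ on $H_2(X_s,\Q)$ is trivial, and
$W_x$ acts faithfully on the root lattice. Hence $\phi_x$ lifts to
$\fh_x$ over $U\setminus\Delta$. The lift is locally bounded, so it
extends holomorphically to $U$. Each lift gives a simultaneous
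resolution near $x$, and the lifts are permuted transitively by $W_x$.
We choose the one whose system of simple roots is positive for $\eta$.

These resolutions are isomorphisms away from the singular points of the
fibers. They may therefore be chosen independently for each $x$ and
glued to the rest of the family.
\end{proof}

\subsubsection{}\label{s_extend}

In particular, $f$ has simultaneous resolutions locally on $B$. They
extend the variations of Hodge structure on the cohomology of the smooth
fibers across $\Delta$. By continuity, the extension does not depend on
the resolution.

On a resolved fiber, the class $h=c_1(L)$ is represented by a
semipositive $(1,1)$-form which is positive off the exceptional curves.
Thus $h$ polarizes $\cP^1=H^1$. Since $h^2>0$, the Hodge index theorem
shows that the intersection form polarizes
$\cP^2=h^\perp\subset H^2$.

\subsection{The fibration over a sphere}

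\subsubsection{}

Let $u:S^2\to B$ be a smooth map. The analytic set $\Delta$ has real
codimension at least $2$, so after a small homotopy we may assume that
\[
u^{-1}(\Delta)=\{z_1,\dots,z_r\}
\]
is finite. Let $M$ be the fiber over some other point of $S^2$.

The extension of $R^2f_*\R$ becomes trivial on $S^2$. We may thus view
all the sets $\Sigma_{u(z_l)}$ as subsets of $H_2(M,\Q)$, and choose a
single class
\[
\eta\in H^2(M,\R)
\]
that is nonzero on all their elements.

Near each $u(z_l)$, take the resolution that Lemma \ref{l_chamber}
assigns to $\eta$. Pull it back to a small disc around $z_l$, and glue it
to $u^*\cX$ over the punctured disc. The result is a smooth fiber bundle
\[
\pi:P\to S^2
\]
whose fibers are smooth projective surfaces. Let $M_l$ be the fiber over
$z_l$ and $E_l\subset M_l$ the union of its exceptional curves. By
construction, the parallel transport of $\eta$ is positive on every
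component of
\[
E=E_1\cup\dots\cup E_r\,.
\]

\subsubsection{}

The next lemma is an instance of an argument of Blanchard
\cite{Blanchard}.

\begin{Lemma}\label{l_extend}
The class $\eta$ is the restriction of a class
$\widetilde\eta\in H^2(P,\R)$.
\end{Lemma}

\begin{proof}
In the Wang sequence
\[
H^k(P,\R)\to H^k(M,\R)\xrightarrow{\ \partial\ }H^{k-1}(M,\R)\,,
\]
the map $\partial$ is a derivation of degree $-1$. We have
$\partial h=0$, because $L$ pulls back to $P$.

Let $a\in H^1(M,\R)$. The classes $h^2a$ and $\eta\,h\,a$ vanish for
degree reasons. Applying $\partial$ to the first gives $\partial a=0$.
Applying it to the second then gives $(\partial\eta)\,h\,a=0$. Since $h$
is ample on $M$ and $a$ is arbitrary, the hard Lefschetz theorem implies
$\partial\eta=0$.
\end{proof}

\subsubsection{}

We say that a real $2$-form $\theta$ on $P$ is \emph{positive} at a
point if $\theta(v,Iv)>0$ for all nonzero vertical vectors $v$ at that
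point, where $I$ is the complex structure of the fiber. This is an open
condition. The form is not required to have type $(1,1)$.

\begin{Lemma}\label{l_theta}
There is a closed $2$-form $\theta$ on $P$ that is positive in a
neighborhood of $E$.
\end{Lemma}

\begin{proof}
The intersection form on the components of $E_l$ is nondegenerate. Hence
some real combination $Z$ of these components has the same degree as
$\eta$ on each of them. These degrees are positive, so $Z$ is ample
relative to the contraction of $E_l$, and $Z+Nh$ is a K\"ahler class on
$M_l$ for $N\gg0$. Choose a K\"ahler form in this class. Using a smooth
local trivialization of $P$, extend it to a closed form $\kappa_l$ near
$M_l$.

Choose disjoint neighborhoods $N_l\subset P$ of the $E_l$ that
deformation retract onto them, and a closed form $\theta'$ representing
$\widetilde\eta$. The form $\theta'-\kappa_l$ has zero integral over
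every component of $E_l$, and these components span $H_2(N_l,\R)$.
Therefore $\theta'-\kappa_l=d\alpha_l$ on $N_l$.

Let $\chi_l$ be a function with compact support in $N_l$ that equals $1$
near $E_l$. Then
\[
\theta=\theta'-\sum_ld(\chi_l\,\alpha_l)
\]
agrees with $\kappa_l$ near $E_l$. It is positive at the points of $E$,
and hence nearby.
\end{proof}

\begin{Proposition}\label{p_Ham}
There is a closed $2$-form on $P$ that is positive everywhere.
\end{Proposition}

\begin{proof}
Over a neighborhood of $u(S^2)$, a power of $L$ embeds $\cX$ in a
projective bundle. A Hermitian metric gives a closed form on this bundle
that restricts to the Fubini--Study form on each fiber. Let $\Omega_0$
be its pullback to $P$. Then $\Omega_0(v,Iv)\ge0$ for all vertical $v$,
and $\Omega_0$ is positive on $P\setminus E$.

Let $\theta$ be as in Lemma \ref{l_theta}, positive on an open
neighborhood $N$ of $E$. The form $\Omega_0+\varepsilon\theta$ is
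positive on $N$ for every $\varepsilon>0$. For small $\varepsilon$, it
is also positive on the compact set $P\setminus N$.
\end{proof}

\subsection{Proof of Theorem \ref{t_surf}}

The form of Proposition \ref{p_Ham} makes $P$ a Hamiltonian fibration.
It tames the complex structure of the fibers, so the symplectic and the
complex Chern classes of $T$ agree. Theorem \ref{t_Ham} and Proposition
\ref{p_index} give
\begin{equation}\label{surf_sum}
\sum_{p,q}(-1)^{p+q}\,p\,\deg\cH^{p,q}=0\,.
\end{equation}

The bundles $\cH^{p,p}$ are real and have degree zero. By Section
\ref{s_extend}, the bundles $\cH^{1,0}$ and $\cH^{0,1}$ are pulled back
from a Siegel upper half-space. They have degree zero, and so do their
duals $\cH^{1,2}$ and $\cH^{2,1}$. Thus \eqref{surf_sum} reduces to
\[
\int_{S^2}u^*\gamma(\cP^2)=2\deg\cH^{2,0}=0\,.
\]
The homotopy class of $u$ was arbitrary, and Lemma \ref{l_level}
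completes the proof. \qed

\section{Compact K\"ahler bases}

From now on, $B$ is a compact K\"ahler manifold of dimension $s$ with
K\"ahler form $\omega$ and fundamental group $\Gamma$.

\subsection{Proof of Theorem \ref{t_CT}}

\subsubsection{}\label{s_rank}

Consider a linear combination $\lambda$, with positive coefficients, of
some of the classes $\gamma(\cP^k)$. By Section \ref{s_Griffiths}, it is
represented by a semipositive form whose rank at each point is the rank
of the joint period map of the $\cP^k$ that occur. Let $e$ be the
maximum of this rank, which is also its generic value. Then
\begin{equation}\label{rank}
\int_B\lambda^e\,\omega^{s-e}>0\,,\qquad \lambda^{e+1}=0\,.
\end{equation}

\subsubsection{}

Set
\[
\lambda_{+}=\sum_{k\ \textup{even}}(n-k+1)\,\gamma(\cP^k)\,,\qquad
\lambda_{-}=\sum_{k\ \textup{odd}}(n-k+1)\,\gamma(\cP^k)\,.
\]
We claim that both classes vanish on $\pi_2(B)$. In case (a), this
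follows from Theorem \ref{t_surf}, since $\cP^0$ and $\cP^1$ are
classical. In case (b), one of the two classes involves only classical
variations, and their difference vanishes on spheres by Theorem
\ref{t_Griff}.

By \eqref{Hopf}, the class $\lambda_++\lambda_-$ is the image of some
$\xi\in H^2(\Gamma,\R)$. The map $H^*(\Gamma,\R)\to H^*(B,\R)$ is a ring
homomorphism, so \eqref{rank} gives $\xi^d\ne0$.

\subsubsection{}

Suppose $d=0$. Then all period maps are constant, and so the Hodge
metrics on the $\cP^k$ are flat. By the Lefschetz decomposition, the
monodromy preserves a positive definite form on the real cohomology of a
smooth fiber. It also preserves the integral lattice, and is therefore
finite. This proves the last assertion. \qed

\subsection{Families of mixed parity}

Without the parity condition, the argument can fail only through an
exact cancellation between even and odd degrees.

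\begin{Proposition}\label{p_general}
Suppose $H^2(\Gamma,\R)=0$. Then $\lambda_+=\lambda_-$ for every smooth
polarized family over $B$. In particular, the period maps of the even
cohomology, of the odd cohomology, and of the whole cohomology have the
same generic rank.
\end{Proposition}

\begin{proof}
The class $\lambda_+-\lambda_-$ vanishes on spheres by Theorem
\ref{t_Griff}, so it is zero by \eqref{Hopf}. By \eqref{rank}, the three
ranks are the largest exponents for which the powers of $\lambda_+$,
$\lambda_-$, and $\lambda_++\lambda_-$, respectively, are nonzero.
\end{proof}

\end{document}
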